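\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Dir}{\mathbb{RP}^1}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmL}{\mathrm{L}}
\newcommand{\rmW}{\mathrm{W}}
\newcommand{\rmC}{\mathrm{C}}
\newcommand{\calC}{\mathcal{C}}
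\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\pair{\langle}{\rangle}

\begin{document}

\title[Removable Sets and Kolmogorov Measure]{Removable Sets and Kolmogorov Measure for Stationary Kramers-Fokker-Planck Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we solve the Painlev\'e problem for the stationary Kramers-Fokker-Planck equation with bounded measurable coefficients: we determine the compact sets of positions across which all bounded weak solutions extend.
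A set fails to be removable exactly when it carries a measure on positions and directions that obeys a growth condition and has finite alignment energy. This criterion does not involve the coefficients.
A set of $\sigma$-finite $(n-1)$-dimensional measure is removable if and only if it is purely unrectifiable, and on sets of this size the Kolmogorov measure of an arbitrary bounded open set has a bounded density with respect to the flux.
For larger sets, both implications in the kinetic form of Vitushkin's conjecture are false.
Removability is preserved by $\rmC^{1,1/2}$ diffeomorphisms, and the exponent $1/2$ is sharp.
\end{abstract}

\subjclass[2020]{35Q84, 35B60, 28A75; 35H10, 31C15, 60J45}
\keywords{Kramers-Fokker-Planck, removable set, Painlev\'e problem, rectifiability, Favard length, Perron solution.}

\maketitle
\tableofcontents

\section{Introduction}
We consider the stationary Kramers-Fokker-Planck equation
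\begin{equation}\label{eq:kfp}
\sL u:=\nabla_v\cdot(\mathbf{A}\nabla_v u)+\mathbf{b}\cdot\nabla_v u+v\cdot\nabla_x u=0
\end{equation}
for a function of $\xi=(x,v)\in\R^n\times\R^n$, where $x$ is the position and $v$ the velocity.

\begin{assumption}\label{assump:1}
In all that follows $n\geq2$, the coefficients $\mathbf{A}$ and $\mathbf{b}$ are measurable on $\R^{2n}$, the matrix $\mathbf{A}$ is symmetric, and for some $0<\lambda\leq\Lambda$
\[
\lambda\mathbf{I}\leq\mathbf{A}\leq\Lambda\mathbf{I},\qquad\abs{\mathbf{b}}\leq\Lambda.
\]
\end{assumption}

Our aim is to find out which sets of positions can carry boundary data for \eqref{eq:kfp}.

The model operator $\Delta_v+v\cdot\nabla_x$ generates the process $Z_t=(X_t,V_t)$ given by
\begin{equation}\label{eq:sde}
\begin{cases}
\mathrm{d}X_t=V_t\dd t,\\
\mathrm{d}V_t=\sqrt2\dd B_t,
\end{cases}
\end{equation}
where $B_t$ is a Brownian motion in $\R^n$. For this operator, our question asks which sets are hit by $X_t$. The paths of $X_t$ are $\rmC^1$, so the critical dimension is $n-1$. General criteria for hitting probabilities, such as those in \cite{DS}, give a lower bound by Riesz capacity and an upper bound by Hausdorff measure. Bounds of this kind cannot tell a hypersurface from a Cantor set of the same size.

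For rough coefficients, interior regularity is well understood \cite{GIMV}. At a sufficiently regular wall, boundary regularity was established in \cite{Sil,Zhu}; see \cite{KW} for sharp results with regular coefficients. The trace problem of \cite{AAMN} was recently settled by Niebel and Valentini \cite{NV}, who found that $\rmC^{1,1/2}$ is the threshold regularity of the wall when velocities are bounded. On the side of potential theory, we mention the Wiener-Landis test of \cite{KLT}, the variational formulas for capacity in \cite{Hou}, and the work of Litsg{\aa}rd and Nystr\"om \cite{LN} on absolute continuity of Kolmogorov measure, which concerns boundaries that are graphs in a velocity direction.

Our starting point is the paper of Avelin and Hou \cite{AH}, which contains two theories of the Dirichlet problem for \eqref{eq:kfp}. Their weak solutions live in Lipschitz product domains $\calU\times\calV$. On the wall $\partial\calU\times\calV$ the data matter only up to null sets of the flux $\abs{v\cdot\mathbf{n}_x}\dd S$, as for free transport. Their Perron solutions exist in every bounded open set, with data assigned on the whole boundary, and the construction does not say which part of the boundary is felt. It is natural to expect the rule from the weak theory to persist: a wall should be felt exactly when it is met by a set of straight lines of positive measure.

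In the first part of the paper, we characterize the removable sets, with no assumption on their size or regularity. In the second part, we show that the expected rule is correct for walls of $\sigma$-finite $\calH^{n-1}$ measure, and that it fails in both directions beyond this class.

\subsection{The Painlev\'e problem}
Painlev\'e asked for a geometric description of the compact planar sets that are removable for bounded analytic functions. Vitushkin conjectured that they are the sets of zero Favard length, that is, the sets missed by almost every line. For sets of finite length this is true, the last step being due to David \cite{Dav}; see \cite{NTV} for Lipschitz harmonic functions in $\R^n$. Mattila \cite{Mat86} showed that the conjecture is false in general, and Jones and Murai \cite{JM} constructed a non-removable set of zero Favard length. Whether a removable set can have positive Favard length is still open \cite{Tol26}. Painlev\'e's problem itself was solved by Tolsa \cite{Tol03}: a set is non-removable if and only if it supports a non-zero measure with linear growth and finite curvature. We answer the counterparts of all these questions for \eqref{eq:kfp}.

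\section{Novelty and contributions}

To our knowledge, no geometric description of the removable sets of positions was available, even for $\Delta_v+v\cdot\nabla_x$. Theorem~\ref{thm:painleve} gives one that has the same form as Tolsa's theorem. Curvature is replaced by an energy that counts pairs of points whose directions are aligned with the chord between them. Theorems~\ref{thm:finite} and~\ref{thm:perron} correspond to David's theorem and to the rectifiability of harmonic measure \cite{AHM}. For the Laplacian, absolute continuity can fail on a rectifiable boundary \cite{BJ}. Here it always holds, and the density is bounded independently of the geometry of the wall. Theorem~\ref{thm:counter} disproves both halves of the kinetic Vitushkin conjecture, including the half whose classical version is open. We make no claim about that classical problem.

Several ideas are borrowed. Theorem~\ref{thm:capacity}, which we use to dispose of the rough coefficients, is a kinetic version of Pierre's theorem on parabolic capacity \cite{Pie}, and Lemma~\ref{lem:pierre} is his argument; see also \cite{AKP}. Theorem~\ref{thm:finite} rests on the Besicovitch-Federer projection theorem. Nonlinear versions of it exist \cite{HJJL}, but we reduce to the linear one by straightening the noise. The counterexamples are random clouds of small copies of Falconer's digital sundial \cite{Fal}, which Burdzy and Kulczycki \cite{BK} also used as a building block. One of them uses a polar set for the heat equation found by Taylor and Watson \cite[Example 3]{TW}. The exponent $1/2$ has a known analogue for Brownian motion with a H\"older drift \cite{ABPR,PS}.

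\section{Main results}\label{sec:main}

We write $Y=v\cdot\nabla_x$ and $\Sp=\Sp^{n-1}$. For $\theta\in\Sp$, $\pi_\theta$ is the orthogonal projection onto $\theta^\perp$. Measures are non-negative Borel measures, and $\norm{\mu}$ is the total mass. We use the spaces
\[
\rmW:=\rmL^2(\R^n;\rmH^1(\R^n)),\qquad \rmH:=\rmH^1_{\mathrm{hyp}}(\R^{2n})=\{u\in\rmW: Yu\in\rmW^*\},
\]
with $\norm{u}_\rmW^2=\norm{u}_{\rmL^2}^2+\norm{\nabla_vu}_{\rmL^2}^2$ and $\norm{u}_\rmH^2=\norm{u}_\rmW^2+\norm{Yu}_{\rmW^*}^2$. We write $a\lesssim b$ for $a\leq Cb$.

\subsection{Removable sets}
Let
\[
\fa(u,\psi):=\int\big(\mathbf{A}\nabla_vu\cdot\nabla_v\psi-(\mathbf{b}\cdot\nabla_vu)\psi\big)\dd\xi .
\]
A \emph{weak solution} of $-\sL u=f$ in an open set $\Omega\subset\R^{2n}$ is a function with $u,\nabla_vu\in\rmL^2_{\mathrm{loc}}(\Omega)$ such that $\fa(u,\psi)+\int uY\psi=\int f\psi$ for all $\psi\in\rmC_c^\infty(\Omega)$. When $f$ is not mentioned, it is zero.

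\begin{definition}
A closed set $F\subset\R^{2n}$ is \emph{removable} for $\sL$ if, for every open $\Omega\subset\R^{2n}$, each $u\in\rmL^\infty(\Omega)$ that is a weak solution in $\Omega\setminus F$ is a weak solution in $\Omega$. A compact set $E\subset\R^n$ is called removable if $E\times\R^n$ is.
\end{definition}

For a compact set $K$ and a Borel set $F$ in $\R^{2n}$, define
\[
\capa(K):=\inf\{\norm{\phi}_\rmH^2:\phi\in\rmC_c^\infty(\R^{2n}),\ \phi\geq1\text{ on }K\},\qquad
\calC(F):=\int_{\R^{2n}}\E_\xi\,e^{-\tau_F}\dd\xi,
\]
where $\tau_F=\inf\{t\geq0:Z_t\in F\}$ for the process \eqref{eq:sde}. Clearly $\calC$ is countably subadditive. Since $Z_t$ has a density for $t>0$, we have $\calC(F)=0$ if and only if $F$ is \emph{polar}, meaning that from every starting point $Z_t\notin F$ for all $t>0$ almost surely.

\begin{theorem}\label{thm:capacity}
Let Assumption~\ref{assump:1} hold. For a closed set $F\subset\R^{2n}$ the following are equivalent:
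\begin{enumerate}
\item $F$ is removable for $\sL$;
\item $\capa(K)=0$ for every compact $K\subset F$;
\item $F$ is polar.
\end{enumerate}
\end{theorem}
The proof is in Section~\ref{sec:capacity}. In particular, removability does not depend on $\mathbf{A}$ and $\mathbf{b}$.

While a particle travels a distance $r$, its direction changes by about $r^{1/2}$. This suggests the following notions. For $(x,\theta)\in\R^n\times\Sp$ and $r>0$ let
\[
T_r(x,\theta):=\{(y,\eta)\in\R^n\times\Sp:\ \abs{y-x}\leq r,\ \abs{\pi_\theta(y-x)}\leq r^{3/2},\ \abs{\eta-\theta}\leq r^{1/2}\}.
\]

\begin{definition}
Let $\kappa\geq1$. We say that $(y,\eta)$ is \emph{$\kappa$-aligned} with $(x,\theta)$ if $r=\abs{y-x}>0$ and the chord direction $e=(y-x)/r$ satisfies $\abs{\theta-e}\leq\kappa r^{1/2}$ and $\abs{\eta-e}\leq\kappa r^{1/2}$. For a measure $\mu$ on $\R^n\times\Sp$ we set
\[
U_\kappa^\mu(x,\theta):=\int_{\{(y,\eta)\ \kappa\text{-aligned with }(x,\theta)\}}\frac{\mathrm{d}\mu(y,\eta)}{\abs{y-x}^{2n-2}},
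\qquad\calI(\mu):=\int U_1^\mu\dd\mu,
\]
and call $\calI(\mu)$ the \emph{alignment energy} of $\mu$.
\end{definition}

\begin{theorem}[Painlev\'e problem]\label{thm:painleve}
Let Assumption~\ref{assump:1} hold. For a compact set $E\subset\R^n$ the following are equivalent:
\begin{enumerate}
\item $E$ is not removable for $\sL$;
\item there is a finite measure $\mu\neq0$ on $E\times\Sp$ such that $\calI(\mu)<\infty$ and
\begin{equation}\label{eq:growth}
\mu(T_r(x,\theta))\leq r^{2n-2}\quad\text{for all }(x,\theta)\in\R^n\times\Sp,\ 0<r\leq1;
\end{equation}
\item there is a finite measure $\mu\neq0$ on $E\times\Sp$ such that $U^\mu_\kappa$ is bounded on $\R^n\times\Sp$ for each $\kappa\geq1$.
\end{enumerate}
Moreover, if $\Phi$ is a $\rmC^{1,1/2}_{\mathrm{loc}}$ diffeomorphism of $\R^n$, then $E$ is removable if and only if $\Phi(E)$ is.
\end{theorem}
This is proved in Section~\ref{sec:painleve}.

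\subsection{Rectifiability and Perron solutions}
A Borel set $E\subset\R^n$ of $\sigma$-finite $\calH^{n-1}$ measure is the union of a countably $(n-1)$-rectifiable set $E^{\mathrm{r}}$ and a purely unrectifiable set. The set $E^{\mathrm r}$ has a unit normal $\pm\mathbf{n}_x$ almost everywhere, and we define the \emph{flux measure} on $E\times\R^n$ by
\[
\mathrm{d}\sigma_E:=\one_{E^{\mathrm r}}(x)\,\abs{v\cdot\mathbf{n}_x}\dd\calH^{n-1}(x)\dd v.
\]
For any compact $E$, let $\Fav(E):=\int_\Sp\calH^{n-1}(\pi_\theta E)\dd\theta$.

\begin{theorem}\label{thm:finite}
Let Assumption~\ref{assump:1} hold, let $E\subset\R^n$ be a Borel set of $\sigma$-finite $\calH^{n-1}$ measure, and let $K\subset E\times\R^n$ be compact. Then $\capa(K)\leq C(n)\sigma_E(K)$, and $K$ is removable if and only if $\sigma_E(K)=0$. In particular, if $E$ is compact, then
\[
E\text{ is removable}\iff E\text{ is purely unrectifiable}\iff\Fav(E)=0.
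\]
\end{theorem}

For the Perron theory we adopt the hypothesis under which it is developed in \cite{AH}.
\begin{assumption}\label{assump:div}
$\nabla_v\cdot\mathbf{b}\geq0$ in the sense of distributions.
\end{assumption}

Let $\Omega\subset\R^{2n}$ be bounded and open, and let $g$ be bounded on $\partial\Omega$. The upper Perron solution $\overline H_g$ is the infimum of the $\mathrm K$-superharmonic functions in $\Omega$ that are bounded below and have lower limit at least $g$ at each boundary point. We need only one fact about this class: a continuous function $u\in\rmH^1_{\mathrm{hyp}}$ with $-\sL u\geq0$ in a product of balls containing $\overline\Omega$ is $\mathrm K$-superharmonic \cite[Section 7.2]{AH}.

If continuous data are resolutive, that is, if their upper and lower Perron solutions agree, then $\overline H_g(\xi)=\int g\dd\omega^\xi$ for $g\in\rmC(\partial\Omega)$. This defines the \emph{Kolmogorov measure} $\omega^\xi$. By \cite[Theorem 5]{AH}, resolutivity holds in every such $\Omega$ when $\nabla_v\mathbf{A}$ is bounded.

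\begin{theorem}\label{thm:perron}
Let Assumptions~\ref{assump:1} and~\ref{assump:div} hold. Let $\Omega\subset\R^n\times B_R$ be a bounded open set, let $\xi\in\Omega$, and let $E\subset\R^n$ be a Borel set of $\sigma$-finite $\calH^{n-1}$ measure. Then
\[
\overline H_{\one_K}(\xi)\leq C\sigma_E(K)\quad\text{for every compact }K\subset\partial\Omega\cap(E\times\R^n),
\]
where $C$ depends only on $n,\lambda,\Lambda,R$ and $\dist(\xi,\partial\Omega)$. If continuous data are resolutive, then $\omega^\xi\leq C\sigma_E$ on $\partial\Omega\cap(E\times\R^n)$.
\end{theorem}

Both theorems are proved in Section~\ref{sec:finite}. For example, let $\Omega=\calU\times\calV$, where $\calU$ is any bounded open set whose boundary has $\sigma$-finite $\calH^{n-1}$ measure. On the wall, $\omega^\xi$ then lives on the rectifiable part and has a bounded Poisson kernel with respect to the flux.

\subsection{Failure of the Vitushkin conjecture}
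Let $\calH^h$ be the Hausdorff measure with gauge $h$. The last theorem shows that $\sigma$-finiteness cannot be relaxed on this scale, and that the exponent $1/2$ in Theorem~\ref{thm:painleve} cannot be lowered.

\begin{theorem}\label{thm:counter}
Let Assumption~\ref{assump:1} hold, let $0<\alpha<1/2$, and let $h>0$ be non-decreasing with $h(r)=o(r^{n-1})$ as $r\to0$. There are compact sets $E_1,E_2,E_3\subset\R^n$ of zero $\calH^h$ measure such that
\begin{enumerate}
\item $\Fav(E_1)=0$, and $E_1$ is not removable;
\item $\Fav(E_2)>0$, and $E_2$ is removable;
\item $E_3$ is removable, and its image under some $\rmC^{1,\alpha}_{\mathrm{loc}}$ diffeomorphism of $\R^n$ is not.
\end{enumerate}
\end{theorem}
The sets are constructed in Section~\ref{sec:counter}.

\begin{remark}
Almost no characteristic line of $Y$ meets $E_1$. Yet for some ball $\calV$, the proof of Theorem~\ref{thm:capacity} gives a non-zero bounded $u\in\rmL^2(\R^n;\rmH^1_0(\calV))$ that solves \eqref{eq:kfp} in $(\R^n\setminus E_1)\times\calV$. On the other hand, $E_2$ stops a positive measure of lines, but by Theorem~\ref{thm:capacity} no trace inequality $\norm{\phi}_{\rmL^1(\nu)}\lesssim\norm{\phi}_\rmH$ holds for any measure $\nu\neq0$ on $E_2\times\R^n$.
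\end{remark}

\section{Preliminaries}

\subsection{Interior regularity}
The following facts are the H\"older estimate, the upper bound for subsolutions and the Harnack inequality of \cite{GIMV}, applied to the time-independent function $u(-x,v)$ in small kinetic cylinders.

\begin{lemma}[\cite{GIMV}]\label{lem:gimv}
Let $u$ be a weak solution of $-\sL u=f$ in $\Omega$, with $f\in\rmL^\infty(\Omega)$.
\begin{enumerate}
\item The function $u$ is continuous in $\Omega$.
\item If $u\geq0$, $f\leq0$ and $K\subset\Omega$ is compact, then $\sup_Ku\leq C\norm{u}_{\rmL^2(\Omega)}$, with $C$ independent of $u$ and $f$.
\item If $u\geq0$, $f=0$ and $\Omega=B_\rho(\xi)\subset\R^n\times B_R$, then $\abs{\{u\geq c\,u(\xi)\}}\geq c$, where $c=c(n,\lambda,\Lambda,\rho,R)>0$.
\end{enumerate}
\end{lemma}

\subsection{The transport term and the model operator}
Let $\calV$ be a ball or $\R^n$. Put $S=\R^n\times\calV$ and $\rmW_0=\rmL^2(\R^n;\rmH^1_0(\calV))$, which we view as a subspace of $\rmW$. The next lemma is standard, and its proof is recalled in Appendix~\ref{app:calculus}.

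\begin{lemma}\label{lem:calculus}\leavevmode
\begin{enumerate}
\item Every $u\in\rmH$ is the limit in $\rmH$ of functions in $\rmC_c^\infty(\R^{2n})$. These can be taken non-negative if $u\geq0$, and at least $1$ on a compact set $K$ if $u\geq1$ a.e.~near $K$.
\item If $u\in\rmW_0$ and $Yu\in\rmW_0^*$, then $\pair{Yu,\Theta(u)}=0$ for every Lipschitz function $\Theta$ with $\Theta(0)=0$. In particular, $\pair{Yu,w}=-\pair{Yw,u}$ for $u,w\in\rmH$.
\end{enumerate}
\end{lemma}

We call a ball $\calV$ \emph{admissible} if $\fa$ is coercive on $\rmW_0$. By the Poincar\'e inequality, all sufficiently small balls are admissible, and under Assumption~\ref{assump:div} all balls are. Given any bounded coercive form $\fa'$ on $\rmW_0$ and $f\in\rmW_0^*$, there is a unique $u\in\rmW_0$ with
\begin{equation}\label{eq:lions}
\fa'(u,\psi)+\int uY\psi\dd\xi=\pair{f,\psi}\quad\text{for all }\psi\in\rmC_c^\infty(S).
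\end{equation}
Existence follows from the Lions-Lax-Milgram theorem \cite[Theorem III.2.1]{Sho}, since $\int\psi Y\psi=0$. By Lemma~\ref{lem:calculus}, we may test \eqref{eq:lions} with $\Theta(u)$, and the transport term then drops out. This gives uniqueness.

In particular, for $0<a\leq1$ the operators
\[
\sM_a:=a(1-\Delta_v)-Y,\qquad\sM_a^*:=a(1-\Delta_v)+Y
\]
are isomorphisms from $\rmH$ onto $\rmW^*$. On $\rmL^2$, the inverse $G_a$ of $\sM_a$ has the lower semicontinuous kernel $G_a(\xi,\xi')=\int_0^\infty e^{-at}p_t^a(\xi,\xi')\dd t$. Here $p^a_t$ is Kolmogorov's kernel
\begin{equation}\label{eq:kernel}
p_t^a=\Big(\frac{\sqrt3}{2\pi at^2}\Big)^ne^{-N_t/a},\qquad
N_t(\xi,\xi')=\frac{\abs{v'-v}^2}{4t}+\frac{3\abs{x'-x-t(v+v')/2}^2}{t^3}.
\end{equation}
It has integral $1$ in each of $\xi$ and $\xi'$, and $p^1_t$ is the transition density of \eqref{eq:sde}.

\subsection{Projections}
We use two theorems from geometric measure theory. The first is the Besicovitch-Federer theorem \cite[Theorem 18.1]{Mat95}: a Borel set in $\R^n$ of $\sigma$-finite $\calH^{n-1}$ measure is purely unrectifiable if and only if almost every line misses it.

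For the second, let $\Dir$ be the set of unoriented directions in the plane, and write $w_A(\theta):=\calH^1(\pi_\theta A)$ for $A\subset\R^2$. The following is a special case of Falconer's theorem on prescribed projections.

\begin{lemma}[Digital sundial \cite{Fal}]\label{lem:sundial}
For every arc $I\subset\Dir$ there is a Borel set $A\subset\R^2$ such that $w_A>0$ a.e.~in $I$ and $w_A=0$ a.e.~outside $I$.
\end{lemma}

\begin{remark}\label{rem:sundial}
This set contains an increasing sequence of compact sets $A_k$ with $\sup_kw_{A_k}>0$ a.e.~in $I$. Indeed, by the Jankov-von Neumann theorem we can measurably select a point of $A$ on each line that meets $A$. By Lusin's theorem, the selection is continuous on increasing compact families of lines that exhaust almost all of these lines. Let $A_k$ be their images.
\end{remark}

\section{Capacity and the proof of Theorem~\ref{thm:capacity}}\label{sec:capacity}

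In the next two lemmas, $\sP$ is one of two operators. Either $\sP=-\sL$ and $\calV$ is an admissible ball, or $\sP=\sM_1$ and $\calV=\R^n$. In the second case $\fa$ stands for the inner product of $\rmW$.

\begin{lemma}\label{lem:penal}
Let $\phi\in\rmC_c^\infty(S)$, and let $O$ be an open set on which $\phi\geq1$. For $m\geq1$, let $u_m\in\rmW_0$ be the solution of
\[
\sP u_m=\mu_m:=m\one_O(1-u_m)\quad\text{in }S.
\]
Then $0\leq u_m\leq1$ and $\norm{u_m}_\rmW^2\lesssim\norm{\mu_m}\lesssim\norm{\phi}_\rmH^2$, with constants that depend only on the boundedness and coercivity of $\fa$.
\end{lemma}
\begin{proof}
The solution exists by \eqref{eq:lions}. Testing with $w=\min(u_m,0)$ or with $w=(u_m-1)_+$ gives $\fa(w,w)\leq0$, so $0\leq u_m\leq1$. Testing with $u_m$ gives $\norm{u_m}_\rmW^2\lesssim\norm{\mu_m}$. Finally,
\[
\norm{\mu_m}\leq\int\phi\,\mu_m=\fa(u_m,\phi)+\int u_mY\phi\lesssim\norm{u_m}_\rmW\norm{\phi}_\rmH\lesssim\norm{\mu_m}^{1/2}\norm{\phi}_\rmH.\qedhere
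\]
\end{proof}

It follows that $\int_O(1-u_m)\to0$. Along a subsequence, $u_m$ converges weakly in $\rmW_0$ to a function $u_O$, and $\mu_m$ converges weakly to a measure $\mu_O$ on $\overline O$. They satisfy
\begin{equation}\label{eq:uO}
\sP u_O=\mu_O,\quad0\leq u_O\leq1,\quad u_O=1\text{ a.e.~in }O,\quad\norm{u_O}_\rmW^2\lesssim\norm{\mu_O}\lesssim\norm{\phi}_\rmH^2.
\end{equation}
The function $u_O$ need not belong to $\rmH$, but it has a majorant that does.

\begin{lemma}\label{lem:pierre}
Let $K\subset S$ be compact. If $u\in\rmW_0$, $\sP u\geq0$ in $S$ and $u\geq1$ a.e.~near $K$, then $\capa(K)\leq C\norm{u}_\rmW^2$. The constant is independent of $u$, and is absolute if $\sP=\sM_1$.
\end{lemma}
\begin{proof}
Let $0\leq\chi(v)\in\rmC_c^\infty(\calV)$ equal $1$ near $K$; if $\calV=\R^n$, take $\chi=1$ instead. Since $\sP u\geq0$, we have $\sM_1^*(\chi u)\leq f$ as distributions, where
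\[
\pair{f,\psi}:=(\chi u,\psi)_\rmW+\fa(u,\chi\psi).
\]
Let $w\in\rmH$ solve $\sM_1^*w=f$, so that $\norm{w}_\rmH\lesssim\norm{u}_\rmW$. Then $\pair{\sM_1\psi,w-\chi u}\geq0$ for $0\leq\psi\in\rmC_c^\infty$, and by Lemma~\ref{lem:calculus} also for $0\leq\psi\in\rmH$. Taking $\psi=G_1g$ with $0\leq g\in\rmL^2$, we obtain $w\geq\chi u$. Thus $w\geq1$ a.e.~near $K$, and $\capa(K)\leq\norm{w}_\rmH^2$ by Lemma~\ref{lem:calculus}.
\end{proof}

\begin{proposition}\label{prop:hit}
For every compact $K\subset\R^{2n}$ we have $\calC(K)\lesssim\capa(K)\lesssim\calC(K)$, with absolute constants. Moreover, there is a measure $\nu$ on $K$ with $\norm{\nu}=\calC(K)$ and $G_1\nu\leq1$ everywhere.
\end{proposition}
\begin{proof}
Take $\sP=\sM_1$ and a bounded open set $O$. Let $\mathsf e$ be an exponential time of mean $1$, independent of $Z$. By the Markov property,
\[
u_m(\xi)=1-\E_\xi\exp\Big(-m\int_0^{\mathsf e}\one_O(Z_t)\dd t\Big)
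\]
satisfies $u_m=G_1(m\one_O(1-u_m))$ everywhere, so it is the function in Lemma~\ref{lem:penal}. Since $O$ is open, $u_m(\xi)$ increases to $\E_\xi e^{-\tau_O}$. Also $\norm{\mu_m}=\int G_1\mu_m=\int u_m$. Hence $\norm{\mu_O}=\calC(O)$, and $G_1\mu_O\leq1$ by lower semicontinuity of the kernel.

If $\phi\geq1$ on $K$, then $2\phi\geq1$ on a neighborhood $O$ of $K$, and \eqref{eq:uO} gives $\calC(K)\leq\calC(O)\lesssim\norm{\phi}_\rmH^2$. Conversely, let $O_j$ be the $1/j$-neighborhood of $K$. By Lemma~\ref{lem:pierre} and \eqref{eq:uO}, $\capa(K)\lesssim\calC(O_j)$. The paths are continuous, so $\tau_{O_j}\uparrow\tau_K$, and $\calC(O_j)\to\calC(K)$ by dominated convergence. Any weak limit point $\nu$ of $\mu_{O_j}$ has the stated properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:capacity}}
By Proposition~\ref{prop:hit}, (2) and (3) are equivalent.

\emph{(1) implies (2).} Since $\calC$ is subadditive, we may assume that $K\subset S=\R^n\times\calV$ with $\calV$ admissible. Take $\sP=-\sL$, let $\phi\in\rmC_c^\infty(S)$ equal $1$ near $K$, and let $u_j=u_{O_j}$ for large $j$. By \eqref{eq:uO}, a subsequence converges weakly in $\rmW_0$ to a function $0\leq u\leq1$, which is a weak solution in $S\setminus K$. As $F$ is removable, $u$ is a weak solution in $S$. So $u=0$ by uniqueness in \eqref{eq:lions}. Now Lemma~\ref{lem:pierre} and \eqref{eq:uO} give
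\[
\capa(K)\lesssim\norm{u_j}_\rmW^2\lesssim\norm{\mu_{O_j}}=\fa(u_j,\phi)+\int u_jY\phi\to0.
\]

\emph{(2) implies (1).} Let $\abs{u}\leq1$ in $\Omega$, and let $u$ be a weak solution in $\Omega\setminus F$. Fix $\zeta\in\rmC_c^\infty(\Omega)$. Choose $\phi_j\in\rmC_c^\infty$ with $\phi_j\geq1$ on $F\cap\supp\zeta$ and $\norm{\phi_j}_\rmH\to0$. Let $\Theta:\R\to[0,1]$ be smooth, with $\Theta=1$ on $(-\infty,1/4]$ and $\Theta=0$ on $[1/2,\infty)$. Then $\zeta_j:=\zeta\Theta(\phi_j)$ belongs to $\rmC_c^\infty(\Omega\setminus F)$, $\zeta_j\to\zeta$ in $\rmW$, and
\begin{equation}\label{eq:Yzeta}
Y\zeta_j=\Theta(\phi_j)Y\zeta+\zeta\Theta'(\phi_j)Y\phi_j.
\end{equation}
By the equation, $\zeta_ju\in\rmH$, and the identity $\pair{Y(\zeta_ju),\zeta_ju}=0$ reads $\fa(u,\zeta_j^2u)=-\int u^2\zeta_jY\zeta_j$. With Young's inequality and \eqref{eq:Yzeta} we get
\[
\norm{\zeta_j\nabla_vu}_{\rmL^2}^2\lesssim1+\norm{Y\phi_j}_{\rmW^*}\norm{\zeta\Theta'(\phi_j)\zeta_ju^2}_\rmW\lesssim1+\norm{\zeta_j\nabla_vu}_{\rmL^2}.
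\]
Thus $\zeta_ju$ is bounded in $\rmW$, and it converges to $\zeta u$ in $\rmL^2$. Since $\zeta$ was arbitrary, $\nabla_vu\in\rmL^2_{\mathrm{loc}}(\Omega)$.

It remains to pass to the limit in $\fa(u,\zeta_j)+\int uY\zeta_j=0$. We now know that $\zeta\Theta'(\phi_j)u$ is bounded in $\rmW$, so the last term of \eqref{eq:Yzeta} contributes $O(\norm{\phi_j}_\rmH)$. Hence $\fa(u,\zeta)+\int uY\zeta=0$.\qed

\section{Alignment energy and the proof of Theorem~\ref{thm:painleve}}\label{sec:painleve}

The energy $\calI$ only sees pairs in a narrow cusp, while the Green function has Gaussian tails, and there is no pointwise bound of the second by the first. We get around this by changing the diffusion constant. This costs a power in the energy but gains an exponential in the tails. For $\beta>0$ and a measure $\nu$ on $\R^{2n}$, let
\begin{gather*}
D_t^\beta(\xi):=\{\xi':\abs{x'-x-tv}\leq\beta t^{3/2},\ \abs{v'-v}\leq\beta t^{1/2}\},\\
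J_\beta(\nu):=\int_0^1t^{-2n}\int\nu(D_t^\beta(\xi))\dd\nu(\xi)\dd t.
\end{gather*}

\begin{lemma}\label{lem:aperture}
For every bounded function $f\geq0$ with compact support,
\[
\norm{G_1f}_\rmW^2\leq C(n,\beta)\big(J_\beta(f\dd\xi)+\norm{f}_{\rmL^1}^2\big).
\]
\end{lemma}
\begin{proof}
Let $u_a=G_af$ and $I_a=\int fu_a=a\norm{u_a}_\rmW^2<\infty$. We have $I_1=\pair{\sM_au_a,u_1}$ and $I_a=\pair{\sM_1u_1,u_a}$. When we add these identities the transport terms cancel, so
\[
I_1+I_a=(1+a)(u_a,u_1)_\rmW\leq2(I_1I_a/a)^{1/2}.
\]
Therefore $I_1\leq4I_a/a$.

Next we estimate $I_a$ by \eqref{eq:kernel}. We always have $p_t^a\leq a^{-n}t^{-2n}$. If $N_t(\xi,\xi')\leq\beta^2/4$, then $\xi'\in D_t^\beta(\xi)$. Otherwise $p_t^a\leq a^{-n}e^{-(1/a-1)\beta^2/4}p_t^1$. Using the last two facts for $t\leq1$, we find
\[
I_1\leq\frac4aI_a\leq4a^{-n-1}\Big(J_\beta(f\dd\xi)+\norm{f}_{\rmL^1}^2+e^{1-(1/a-1)\beta^2/4}I_1\Big).
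\]
For small $a=a(n,\beta)$, the last term is absorbed by the left-hand side.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:painleve}}

\emph{(1) implies (3).} The set $\{v=0\}$ is polar because $n\geq2$. So by Theorem~\ref{thm:capacity}, $\calC(K)>0$ for $K=E\times\{1/R\leq\abs{v}\leq R\}$ and some $R>1$. Let $\nu$ be the measure from Proposition~\ref{prop:hit}, and let $\mu$ be its image under $(x,v)\mapsto(x,v/\abs{v})$.

Fix $\kappa$ and $(x,\theta)$. Let $\xi'=(y,s'\eta)\in K$, where $(y,\eta)$ is $\kappa$-aligned with $(x,\theta)$, $y-x=re$ and $r\leq1$. Suppose that
\[
s'\leq s\leq s'+r^{1/2},\qquad r/s'\leq t\leq r/s'+r^{3/2}.
\]
Then $t$ is comparable to $r$, both $s\theta$ and $s'\eta$ are within $Cr^{1/2}$ of $s'e$, and $\abs{y-x-ts'e}\leq Rr^{3/2}$. Hence $N_t((x,s\theta),\xi')\leq C(\kappa,R)$, and
\[
\int_0^{R+1}G_1((x,s\theta),\xi')\dd s\gtrsim r^{1/2}\,r^{3/2}\,r^{-2n}=r^{2-2n}.
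\]
We integrate this with respect to $\nu$ and use $G_1\nu\leq1$. The points with $r>1$ contribute at most $\norm{\mu}$ to $U_\kappa^\mu(x,\theta)$. So $U_\kappa^\mu$ is bounded.

\emph{(3) implies (2).} Clearly $\calI(\mu)<\infty$. Every point of $T_r(x,\theta)$ is $2$-aligned with $(x-2r\theta,\theta)$, at a distance between $r$ and $3r$. Hence $\mu(T_r(x,\theta))\leq(3r)^{2n-2}\sup U_2^\mu$, and a multiple of $\mu$ satisfies \eqref{eq:growth}.

\emph{(2) implies (1).} Let $\nu$ be the image of $\mu\otimes\one_{[1,2]}(s)\dd s$ under $(x,\theta,s)\mapsto(x,s\theta)$. We first show that
\begin{equation}\label{eq:Jnu}
J_{1/10}(\nu)\lesssim\calI(\mu).
\end{equation}
Let $t\leq1$, $s,s'\in[1,2]$ and $(y,s'\eta)\in D_t^{1/10}(x,s\theta)$, and write $y-x=re$. Then $0.9\,t\leq r\leq2.1\,t$, and both $\abs{e-\theta}$ and $\abs{\eta-\theta}$ are at most $t^{1/2}/5$. So $(y,\eta)$ is $1$-aligned with $(x,\theta)$. Moreover, $\abs{t-r/s}\leq r^{3/2}$ and $\abs{s'-s}\leq r^{1/2}$. For fixed $(x,\theta)$ and $(y,\eta)$, the integral of $t^{-2n}$ over such triples $(t,s,s')$ is thus at most $Cr^{2-2n}$. This proves \eqref{eq:Jnu}.

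Let $f_\delta$ be the convolution of $\nu$ with the uniform probability density on $B_{\delta^{3/2}}\times B_{\delta^{1/2}}$. We claim that $J_{1/20}(f_\delta\dd\xi)$ stays bounded as $\delta\to0$. Put $M=3600$. Moving $\xi$ and $\xi'$ by elements of $B_{\delta^{3/2}}\times B_{\delta^{1/2}}$ changes $v'-v$ by at most $2\delta^{1/2}$, and $x'-x-tv$ by at most $2\delta^{3/2}+t\delta^{1/2}$. For $t\geq M\delta$ these errors are at most $t^{1/2}/20$ and $t^{3/2}/20$. So the times $t\geq M\delta$ contribute at most $J_{1/10}(\nu)$.

For $t\leq M\delta$ and $\xi=(x,v)\in\supp f_\delta$ we have
\[
t^{-2n}\int_{D_t^{1/20}(\xi)}f_\delta\lesssim\sup_{D_t^{1/20}(\xi)}f_\delta\lesssim\delta^{-2n}\nu\big(\{\xi':\abs{x'-x-tv}\leq C\delta^{3/2},\ \abs{v'-v}\leq C\delta^{1/2}\}\big).
\]
For small $\delta$ we have $1/2\leq\abs{v}\leq3$. A given $\xi'$ therefore lies in the last set for a set of times of length $O(\delta^{3/2})$, and only if $(x',v'/\abs{v'})\in T_{C\delta}(x,v/\abs{v})$ and $\abs{v'}=\abs{v}+O(\delta^{1/2})$. By \eqref{eq:growth}, the integral over $0<t<M\delta$ is at most
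\[
C\delta^{-2n}\,\delta^{3/2}\,\delta^{2n-2}\,\delta^{1/2}=C.
\]
Since $\norm{f_\delta}_{\rmL^1}=\norm{\mu}$, the claim follows.

By Lemma~\ref{lem:aperture}, $G_1f_\delta$ is bounded in $\rmW$. Thus for $\phi\in\rmC_c^\infty(\R^{2n})$,
\[
\int\phi\dd\nu=\lim_{\delta\to0}\pair{\sM_1^*\phi,G_1f_\delta}\leq C\norm{\phi}_\rmH.
\]
Hence $\capa(\supp\nu)>0$, and $E$ is not removable by Theorem~\ref{thm:capacity}.

\emph{Invariance.} Let $\mu$ be as in (3). The map $\Psi=\Phi^{-1}$ is also $\rmC^{1,1/2}_{\mathrm{loc}}$, and it lifts to the homeomorphism $\widehat\Psi(x,\theta)=(\Psi(x),D\Psi(x)\theta/\abs{D\Psi(x)\theta})$. Suppose that $y\in\Phi(E)$ and that $(y,\eta)$ is $\kappa$-aligned with $(x,\theta)$ at distance $r\leq1$. Then the three vectors
\[
\frac{\Psi(y)-\Psi(x)}{r},\qquad D\Psi(x)\theta,\qquad D\Psi(y)\eta
\]
have lengths comparable to $1$ and differ by at most $C\kappa r^{1/2}$. So $\widehat\Psi(y,\eta)$ is $C\kappa$-aligned with $\widehat\Psi(x,\theta)$, at a distance comparable to $r$. The image of $\mu$ under $\widehat\Psi^{-1}$ therefore satisfies (3) for $\Phi(E)$. The converse follows by exchanging $\Phi$ and $\Psi$.\qed

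\section{Walls of \texorpdfstring{$\sigma$}{sigma}-finite measure}\label{sec:finite}

The following formula of Crofton-Rice type counts the crossings of a wall by the process.

\begin{lemma}\label{lem:rice}
Let $E\subset\R^n$ be a Borel set of $\sigma$-finite $\calH^{n-1}$ measure. For every Borel set $F\subset E\times\R^n$,
\begin{equation}\label{eq:rice}
\int_{\R^{2n}}\E_\xi\sum_{t>0:\,Z_t\in F}e^{-t}\dd\xi=\sigma_E(F).
\end{equation}
\end{lemma}
\begin{proof}
Both sides are countably additive in $F$. So we may assume that $E$ either lies in a $\rmC^1$ hypersurface $\Gamma$ or is purely unrectifiable. Write $X_t=x+tv+q(t)$, where $q(t)=\sqrt2\int_0^tB_s\dd s$. By Fubini's theorem, it suffices to prove \eqref{eq:rice} for each fixed path $q\in\rmC^1$.

In the first case, fix $v$. The map $(y,t)\mapsto x=y-tv-q(t)$ from $\Gamma\times(0,\infty)$ to $\R^n$ is $\rmC^1$, with Jacobian $\abs{\mathbf{n}_y\cdot(v+\dot q(t))}$. The area formula gives
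\[
\int_{\R^n}\sum_{t>0:\,Z_t\in F}e^{-t}\dd x=\int_0^\infty e^{-t}\int_\Gamma\one_F(y,v+\dot q(t))\,\abs{\mathbf{n}_y\cdot(v+\dot q(t))}\dd\calH^{n-1}(y)\dd t,
\]
and integration in $v$ yields $\sigma_E(F)$.

In the second case, we must show that $X$ misses $E$ for a.e.~$(x,v)$. Write $x=(\bar x,x_n)$, and likewise for $v$ and $q$. Fix $x_n$ and $v_n$, so that the last coordinate $\ell(t)=x_n+tv_n+q_n(t)$ of $X_t$ is fixed. Let $I$ be one of the countably many components of $\{t>0:\dot\ell(t)\neq0\}$. The map
\begin{equation}\label{eq:straight}
(\bar y,y_n)\mapsto(\bar y-\bar q(t),\,t),\qquad t=(\ell|_I)^{-1}(y_n),
\end{equation}
is a $\rmC^1$ diffeomorphism from $\R^{n-1}\times\ell(I)$ onto $\R^{n-1}\times I$. It does not depend on $(\bar x,\bar v)$, and it sends $X_t$ to $(\bar x+t\bar v,t)$. The image of the part of $E$ in this slab is purely unrectifiable and has $\sigma$-finite measure. By the Besicovitch-Federer theorem, the line $t\mapsto(\bar x+t\bar v,t)$ misses it for a.e.~$(\bar x,\bar v)$.

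The same argument applies to the other coordinates. So for a.e.~$(x,v)$, the path can meet $E$ only at a time when $V_t=0$. For almost every $q$ this happens only for a null set of $v$, since $n\geq2$, and the remaining $q$ do not affect \eqref{eq:rice}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}
The set $K$ has zero Lebesgue measure. For $\xi\notin K$, the quantity $e^{-\tau_K}$ is either zero or a term of the sum in \eqref{eq:rice} with $F=K$. Hence $\calC(K)\leq\sigma_E(K)$. Conversely, if $\calC(K)=0$, then the sum is almost surely empty, and $\sigma_E(K)=0$. The claims about $K$ now follow from Proposition~\ref{prop:hit} and Theorem~\ref{thm:capacity}. Finally, $\sigma_E=0$ if and only if $E$ is purely unrectifiable, which is equivalent to $\Fav(E)=0$ by the Besicovitch-Federer theorem.\qed

\subsection{Proof of Theorem~\ref{thm:perron}}
We apply Lemma~\ref{lem:penal} with $\sP=-\sL$ and $\calV=B_{R+1}$. Let $d=\dist(\xi,\partial\Omega)$ and $\eps>0$. Multiplying a competitor for $\capa(K)$ by a cutoff in $v$ that equals $2$ on $B_R$, we find $\phi\in\rmC_c^\infty(S)$ with $\phi\geq2$ on $K$ and $\norm{\phi}_\rmH^2\lesssim\capa(K)+\eps$. Let $O\supset K$ be an open set, disjoint from $B_{d/2}(\xi)$, on which $\phi\geq1$.

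By Lemma~\ref{lem:gimv}(1), $u_m$ is continuous in $S$. The function $1-u_m\geq0$ satisfies $-\sL(1-u_m)\leq0$ and tends to zero in $\rmL^2(O)$. By Lemma~\ref{lem:gimv}(2), we can fix $m$ so that $u=u_m\geq1/2$ on $K$. Then $2u$ is $\mathrm K$-superharmonic, and $g=2u|_{\partial\Omega}$ is continuous with $g\geq\one_K$. Therefore
\begin{equation}\label{eq:upper}
\overline H_{\one_K}(\xi)\leq\overline H_g(\xi)\leq2u(\xi).
\end{equation}

To estimate $u(\xi)$, we test the equation with $\min(u,k)$, where $k>0$. The drift term equals $-\int\mathbf{b}\cdot\nabla_v\big(\int_0^u\min(s,k)\dd s\big)$, which is non-negative by Assumption~\ref{assump:div}. With the Poincar\'e inequality we get
\[
k^2\abs{\{u\geq k\}}\lesssim\norm{\nabla_v\min(u,k)}_{\rmL^2}^2\lesssim k\norm{\mu_m}.
\]
If $u(\xi)>0$, take $k=c\,u(\xi)$, with $c$ from Lemma~\ref{lem:gimv}(3) for the ball $B_{d/2}(\xi)$. By Lemma~\ref{lem:penal} and Theorem~\ref{thm:finite},
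\[
u(\xi)\lesssim\norm{\mu_m}\lesssim\capa(K)+\eps\lesssim\sigma_E(K)+\eps.
\]
Together with \eqref{eq:upper}, this proves the first claim. If continuous data are resolutive, then $\omega^\xi(K)\leq\overline H_g(\xi)$, so $\omega^\xi(K)\leq C\sigma_E(K)$ as well. The bound extends to Borel sets by inner regularity of $\omega^\xi$.\qed

\section{Counterexamples and the proof of Theorem~\ref{thm:counter}}\label{sec:counter}

Straight lines and paths of $X$ are easy to separate by an obstacle that depends on the direction. We show that such an obstacle can be imitated by one that depends only on the position. The construction takes place in the plane.

A probability measure on $\rmC^1([0,1];\R^2)$ will be called \emph{diffuse} if almost every curve has non-vanishing velocity and, for each null set $N\subset\Dir$, almost every curve spends zero time with its direction in $N$. The \emph{lift} of such a curve $\gamma$ is $\widehat\gamma(t)=(\gamma(t),[\dot\gamma(t)])\in\R^2\times\Dir$. We also write $\gamma$ for the image of the curve, and $A^\rho$ for the open $\rho$-neighborhood of a set $A$. The following lemma is proved in Appendix~\ref{app:dilation}.

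\begin{lemma}\label{lem:dilation}
Let $A\subset\R^2$ be compact and $\rho>0$. Let $\Gamma$ be a $\rmC^1$ graph over a compact interval of one of the axes, with tangent direction $\theta$. Then
\[
\int_\Gamma w_A(\theta)\dd\calH^1\leq\liminf_{\delta\to0}\frac{\abs{\Gamma-\delta A^\rho}}{\delta}\leq\limsup_{\delta\to0}\frac{\abs{\Gamma-\delta A^\rho}}{\delta}\leq\int_\Gamma w_{A^{2\rho}}(\theta)\dd\calH^1.
\]
\end{lemma}

\begin{proposition}[Separation]\label{prop:separation}
Let $\mathsf P$ and $\mathsf Q$ be diffuse, and let $\Sigma\subset\R^2\times\Dir$ be $\sigma$-compact. Suppose that $\{t:\widehat\gamma(t)\in\Sigma\}$ is dense in $[0,1]$ for $\mathsf P$-a.e.~$\gamma$, and empty for $\mathsf Q$-a.e.~$\gamma$. Let $h_1(r)=o(r)$. Then there is a compact set $E\subset\R^2$ with
\[
\mathsf P(\gamma\text{ meets }E)>0,\qquad\mathsf Q(\gamma\text{ meets }E)=0,
\]
which for each $\eps>0$ is covered by some number $N$ of discs of a common diameter $r<\eps$, with $Nh_1(r)<\eps$.
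\end{proposition}
\begin{proof}
We claim that for every bounded open $O\subset\R^2$ and $\eps>0$ there is an open set $O'$, covered by discs as in the statement, such that $\overline{O'}\subset O$ and
\begin{equation}\label{eq:step}
\mathsf P(\gamma\text{ meets }O\text{ but not }O')+\mathsf Q(\gamma\text{ meets }O')\leq15\eps.
\end{equation}
Given the claim, start from a disc $O_0$ that is met with $\mathsf P$-probability at least $1/2$. Obtain $O_j$ from $O_{j-1}$ with $\eps=2^{-j}/100$, and let $E=\bigcap O_j=\bigcap\overline{O_j}$. By compactness, a curve that meets every $O_j$ meets $E$. So $E$ has the required properties. We prove the claim in three steps.

\emph{Step 1: an obstacle in phase space.} For $\mathsf P$-a.e.~curve that meets $O$, the lift meets $\Sigma\cap(O\times\Dir)$. Choose a compact subset $\Sigma_0$ of this set such that
\[
\mathsf P(\gamma\text{ meets }O,\ \widehat\gamma\text{ misses }\Sigma_0)<\eps.
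\]
For $\mathsf Q$-a.e.~curve, the lift has positive distance from $\Sigma_0$. We can therefore cover $\Sigma_0$ by finitely many products $D_i\times I_i$ of open discs and open arcs, with $\overline{D_i}\subset O$, so that
\begin{equation}\label{eq:Qsmall}
\mathsf Q\big(\widehat\gamma\text{ meets }\textstyle\bigcup_i\overline{D_i}\times\overline{I_i}\big)<\eps.
\end{equation}

\emph{Step 2: the sundials.} Let $A_i=A_{i,k}$ be the $k$-th compact set from Remark~\ref{rem:sundial} for the arc $I_i$. With $\delta$ running through a sequence that tends to zero, put
\[
m_{\rho,\delta}(\gamma):=\frac1\delta\sum_i\abs{D_i\cap(\gamma-\delta A_i^\rho)},\qquad m(\gamma):=\lim_{\rho\to0}\liminf_{\delta\to0}m_{\rho,\delta}(\gamma).
\]
If $\widehat\gamma$ meets $\Sigma_0$, then $\gamma$ contains a graph $\Gamma$ whose lift lies in some $D_i\times I_i$. Since $\mathsf P$ is diffuse, for $\mathsf P$-almost every such curve we have $\int_\Gamma w_{A_{i,k}}(\theta)\dd\calH^1>0$ for large $k$. Then $m(\gamma)>0$ by Lemma~\ref{lem:dilation}. As $m$ increases with $k$, we can fix $k$, and then $L>0$, such that
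\begin{equation}\label{eq:L}
\int_{\{\gamma\text{ meets }O\}}e^{-Lm(\gamma)}\dd\mathsf P<3\eps.
\end{equation}

Now let $\gamma$ lie outside the event in \eqref{eq:Qsmall}. For each $i$, the compact set $\{t:\gamma(t)\in\overline{D_i}\}$ has a neighborhood made of finitely many intervals, on each of which $\gamma$ is a graph with directions outside $I_i$. For small $\delta$, the rest of the curve does not contribute to the $i$-th term of $m_{\rho,\delta}$. Since $A_i$ is compact, $w_{A_i^{2\rho}}$ decreases to $w_{A_i}$ as $\rho\to0$, and $w_{A_i}=0$ a.e.~outside $I_i$. By Lemma~\ref{lem:dilation} and the diffuseness of $\mathsf Q$, we get $\lim_\rho\limsup_\delta m_{\rho,\delta}(\gamma)=0$ for $\mathsf Q$-almost every such $\gamma$. So we can fix $\rho$ with
\begin{equation}\label{eq:rho}
\int\min\Big(1,L\limsup_{\delta\to0}m_{\rho,\delta}(\gamma)\Big)\dd\mathsf Q<2\eps.
\end{equation}

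\emph{Step 3: a random cloud.} Take independent Poisson point processes $\Pi_i$ in $D_i$ with intensity $L/\delta$, and let
\[
O':=\bigcup_i\bigcup_{z\in\Pi_i}(z+\delta A_i^\rho).
\]
For small $\delta$ we have $\overline{O'}\subset O$. A fixed curve misses $O'$ with probability $\exp(-Lm_{\rho,\delta}(\gamma))$. By \eqref{eq:L}, \eqref{eq:rho} and Fatou's lemma, the left-hand side of \eqref{eq:step} has expectation less than $5\eps$ for small $\delta$. The number $N$ of points has expectation $N_0/\delta$, with $N_0$ independent of $\delta$. By Markov's inequality, some realization satisfies both \eqref{eq:step} and $N\leq3N_0/\delta$. Each piece of $O'$ lies in a disc of diameter $r=C\delta$, and $Nh_1(r)\to0$ as $\delta\to0$. This proves the claim.
\end{proof}

We need one family of polar sets. Let
\[
\Gamma_0:=\Big\{\Big(\sum_{j\geq1}3\epsilon_j4^{-j},\ \sum_{j\geq1}\epsilon_j2^{-j}\Big):\epsilon_j\in\{0,1\}\Big\}\subset\R^2
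\]
be the set of Taylor and Watson. Its projection on the first axis is a Cantor set $\mathcal K$ of dimension $1/2$, and its projection on the second axis is $[0,1]$.

\begin{lemma}\label{lem:tw}
Let $n=2$, and let $\Gamma$ be a translate of $\Gamma_0$ or of $\mathcal K\times\{0\}$. Then the set $F=\{(x,v):v_1\neq0,\ (x_1,v_2/v_1)\in\Gamma\}$ is polar.
\end{lemma}
\begin{proof}
For each $k$, the set $\Gamma$ is covered by $2^k$ boxes $[t_j,t_j+4^{-k}]\times[p_j,p_j+2^{-k}]$, where the $t_j$ are at least $3\cdot4^{-k}$ apart. Take $\Psi\in\rmC_c^\infty((-1,2)\times\R)$ with $\partial_p\Psi=1$ on $[0,1]^2$, and set
\[
\Psi_k(t,p):=2^{-k}\sum_j\Psi\big(4^k(t-t_j),2^k(p-p_j)\big),\qquad\psi_k:=\partial_p\Psi_k.
\]
The terms have disjoint supports, of total area $O(4^{-k})$. Hence $\psi_k=1$ on $\Gamma$, $\psi_k\to0$ in $\rmL^2$, and $\partial_p\psi_k$ and $\partial_t\Psi_k$ are bounded in $\rmL^2$.

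Given a compact $K\subset F$, let $\chi\in\rmC_c^\infty(\{v_1\neq0\})$ equal $1$ on $K$, and put $\phi_k=\chi\,\psi_k(x_1,v_2/v_1)$. Since
\[
Y\big[\psi_k(x_1,v_2/v_1)\big]=\partial_{v_2}\big[v_1^2\,(\partial_t\Psi_k)(x_1,v_2/v_1)\big],
\]
the sequence $\phi_k$ is bounded in $\rmH$. It tends to zero in $\rmL^2$, and hence weakly in $\rmH$. By Mazur's lemma, convex combinations of the $\phi_k$ tend to zero in norm. They equal $1$ on $K$, so $\capa(K)=0$. As $F$ is $\sigma$-compact, it is polar by Proposition~\ref{prop:hit}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:counter}}
Let $(x,v)$ be a standard Gaussian vector in $\R^2\times\R^2$. Let $\mathsf S$ be the law of the segment $(x+tv)_{0\leq t\leq1}$, and let $\mathsf X$ be the law of the planar path $(X_t)_{0\leq t\leq1}$ started from $(x,v)$. Both laws are diffuse.

For a compact $E\subset\R^2$, let $\widetilde E=E\times[0,1]^{n-2}$. Countably many translates of $\widetilde E$ cover $E\times\R^{n-2}$. So $\Fav(\widetilde E)=0$ if and only if $\mathsf S$-a.e.~curve misses $E$. In the same way, by Theorem~\ref{thm:capacity} and the Markov property, $\widetilde E$ is removable if and only if $\mathsf X$-a.e.~curve misses $E$. If $E$ comes from Proposition~\ref{prop:separation} with $h_1(r)=r^{2-n}h(\sqrt n\,r)$, then $\calH^h(\widetilde E)=0$. It remains to choose $\mathsf P$, $\mathsf Q$ and $\Sigma$ in each case. We describe non-vertical directions by their slope $p$.

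(1) Take $\mathsf P=\mathsf X$, $\mathsf Q=\mathsf S$ and $\Sigma=\{p\in\Q\}$. Almost surely the direction of $X$ is continuous and constant on no interval, so its slope is rational at a dense set of times. Almost every segment has irrational slope.

(2) Take $\mathsf P=\mathsf S$, $\mathsf Q=\mathsf X$ and $\Sigma=\{(x_1,p)\in\Gamma_0+\Q^2\}$. By Lemma~\ref{lem:tw}, the lift of $X$ misses $\Sigma$ almost surely. For each $p$, the set of $x_1$ with $(x_1,p)\in\Gamma_0+\Q^2$ is non-empty and invariant under rational translations. So the lift of every non-vertical segment meets $\Sigma$ at a dense set of times.

(3) Take $\mathsf Q=\mathsf X$ and $\Sigma=\{x_1\in\mathcal K+\Q,\ p\in\Q\}$. Again the lift of $X$ misses $\Sigma$ by Lemma~\ref{lem:tw}. Fix $\alpha<\beta<1/2$. Let $g_0$ be a fractional Brownian motion on $\R$ with Hurst index $\beta$, and let $g$ be the sum of $g_0$ and an independent standard Gaussian constant. Almost surely
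\[
\Phi_g(x_1,x_2):=\Big(x_1,\ x_2+\int_0^{x_1}g(t)\dd t\Big)
\]
is a $\rmC^{1,\alpha}_{\mathrm{loc}}$ diffeomorphism. It adds $g(x_1)$ to the slope of a curve.

We use a Fourier argument of Kahane \cite{Kah}. Let $f$ be a continuous function on an open interval. This interval contains a similar copy $\mathcal K'\subset\mathcal K+\Q$ of $\mathcal K$, with natural probability measure $\varrho$. Since $\beta<1/2$,
\[
\E\int_\R\Big|\int e^{is(f+g_0)}\dd\varrho\Big|^2\dd s\leq\sqrt{2\pi}\iint\abs{t-t'}^{-\beta}\dd\varrho(t)\dd\varrho(t')<\infty.
\]
So $(f+g_0)(\mathcal K')$ has positive length almost surely. Almost every translate of a set of positive length meets $\Q$. Hence $(f+g)(\mathcal K')$ meets $\Q$ almost surely.

For $\mathsf X$-a.e.~$\gamma$, the set $\{t:\dot\gamma_1(t)\neq0\}$ is open and dense. On each of its subintervals with rational endpoints, the slope of $\gamma$ is a continuous function $f$ of $x_1$, and the preceding paragraph applies. By Fubini's theorem, we can fix $g$ such that for $\mathsf X$-a.e.~$\gamma$ the lift of $\Phi_g\circ\gamma$ meets $\Sigma$ at a dense set of times. Let $\mathsf P$ be the law of $\Phi_g\circ\gamma$, which is diffuse because $Z_t$ has a density. Proposition~\ref{prop:separation} gives a set $E$ that is missed by $\mathsf X$-a.e.~curve, while $\Phi_g^{-1}(E)$ is met with positive probability. We extend $\Phi_g^{-1}=\Phi_{-g}$ to $\R^n$ by the identity in the remaining coordinates, and the proof is complete.\qed

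\appendix

\section{Proof of Lemma~\ref{lem:calculus}}\label{app:calculus}
(1) We first multiply $u$ by a wide cutoff in $v$, which commutes with $Y$. We then multiply by a wide cutoff in $x$. Its commutator with $Y$ is small in $\rmL^2$, because $v$ is now bounded. Next we mollify in $x$, which also commutes with $Y$. The result is a compactly supported function in $\rmH^1(\R^{2n})$, which we mollify in all variables. Each step makes an arbitrarily small error in $\rmH$, and preserves the two inequalities in the statement.

(2) We approximate $u$ by functions $u_k$, using (1) if $\calV=\R^n$ and mollification in $x$ if $\calV$ is a ball. Then $\pair{Yu_k,\Theta(u_k)}=\int Y\big(\int_0^{u_k}\Theta\big)\dd\xi=0$. Moreover, $Yu_k\to Yu$ strongly in $\rmW_0^*$ and $\Theta(u_k)\to\Theta(u)$ weakly in $\rmW_0$, so we can pass to the limit. The last assertion follows by polarization.\qed

\section{Proof of Lemma~\ref{lem:dilation}}\label{app:dilation}
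Let $\Gamma=\{(t,g(t)):t\in I\}$. For $t\in I$ at distance at least $C\delta$ from the endpoints, the vertical section of $\Gamma-\delta A^\rho$ over $t$ is
\[
g(t)+\delta\Big\{\frac{g(t+\delta a)-g(t)}{\delta}-b:\ (a,b)\in A^\rho\Big\}.
\]
The other sections contribute an area $O(\delta^2)$. The difference quotient converges uniformly to $g'(t)a$. For small $\delta$, the set in braces therefore contains $\ell_t(A)$ and is contained in $\ell_t(A^{2\rho})$, where $\ell_t(a,b)=g'(t)a-b$. The length of $\ell_t(A)$ is $(1+g'(t)^2)^{1/2}w_A(\theta)$, and likewise for $A^{2\rho}$. Integration in $t$ gives the lemma.\qed

\end{document}
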